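\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Def}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Null controllability for the 3D rotating Stokes and Boussinesq equations with one scalar control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the 3D Stokes system with any nonzero Coriolis force is null controllable by a single localized scalar control of fixed direction, in every smooth bounded domain and in any time. The linearized rotating Boussinesq system is likewise null controllable by a heat source alone. Both statements are false without rotation.
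\end{abstract}

\section{Introduction}

This paper is concerned with the controlled Stokes system in a rotating frame
\begin{equation}\label{eq:S}
\left\{
\begin{array}{l}
u_t-\nu\Delta u+\Omega\times u+\na p=h\one_\omega e\quad\text{in }(0,T)\times D,\\
\dv u=0,\qquad u|_{\p D}=0,\\
u(0)=u_0.
\end{array}
\right.
\end{equation}
Here $D\subset\R^3$ is a bounded connected open set of class $C^\infty$, $\nu>0$ is the viscosity, and $\Omega\in\R^3$ is twice the angular velocity of the container. The control $h$ is a scalar function. It acts in a nonempty open set $\omega\subset D$, along a fixed unit vector $e$. The books \cite{CDGG,Green} describe the role of the Coriolis force in the dynamics of contained fluids. The basic example of a force of fixed direction is buoyancy, so we also consider
\begin{equation}\label{eq:B}
\left\{
\begin{array}{l}
u_t-\nu\Delta u+\Omega\times u+\na p=\vartheta e,\\
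\vartheta_t-\kappa\Delta\vartheta+\beta\,u\cdot e=h\one_\omega,\\
\dv u=0,\qquad (u,\vartheta)|_{\p D}=0,\\
(u,\vartheta)(0)=(u_0,\vartheta_0),
\end{array}
\right.
\end{equation}
with $\kappa>0$ and $\beta\in\R$. This is the rotating Boussinesq system linearized at the state of rest with temperature $\beta\,x\cdot e$, which may be stable or unstable. Either system is called {\bf null controllable} in time $T$ if every initial state of finite energy can be brought to zero at time $T$ by some $h\in L^2((0,T)\times\omega)$.

For $\Omega=0$, controllability by a force with three free components goes back to \cite{Ima,FGIP1}. Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP2} removed one component when $\omega$ touches the boundary. Coron and Guerrero \cite{CG} then obtained the following result for an arbitrary control set.

\begin{Theorem}[\cite{CG}]\label{Th:CG}
Let $T>0$ and $i\in\{1,2,3\}$. The Stokes system in $D$ with the no-slip condition is null controllable in time $T$ by forces $v\one_\omega$, where $v\in L^2((0,T)\times\omega)^3$ and $v_i=0$.
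\end{Theorem}

See \cite{CarG} for the nonlinear version and \cite{CFS} for the optimal cost $e^{C/T}$. For the 3D Boussinesq system, Carre\~no \cite{Car} uses two scalar controls, a heat source and a horizontal force; see also \cite{HS}.

With one scalar control the geometry of $D$ comes into play. Lions and Zuazua \cite{LZ} considered \eqref{eq:S} with $\Omega=0$ in a cylinder with axis $e$. They proved approximate controllability for generic cross sections, and showed that it fails for the disc, even if $\omega=D$. Coron and Lissy \cite{CL} circumvented this obstruction for the Navier-Stokes equations by means of the convective term, and global results with a scalar control have appeared very recently \cite{NS1,NS2}. These theorems rest on the nonlinearity and do not apply to the linear equations. One may therefore ask whether there is a linear physical effect which removes the obstruction in all containers at once.

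We prove that the Coriolis force does so, however weak it is and whatever the direction of its axis. To our knowledge this was not known even for approximate controllability.

By duality, one has to estimate a solution $\varphi$ of the adjoint system from the values of $\varphi\cdot e$ in $\omega$. Say $e=e_3$. In \cite{CG}, two components are estimated in $D$ by Carleman inequalities, and the third is read off from $\dv\varphi=0$. This last step is not available to us, since the horizontal solenoidal flows remain invisible. We replace it by the following observation. If $\varphi_3\equiv0$, then
$$
f=\Omega\cdot\na\varphi
$$
is horizontal, divergence free and, by the no-slip condition, tangent to $\p D$. On the other hand, the vorticity equation shows that $f$ is orthogonal to all horizontal solenoidal test fields. Hence $f=0$, and so $\varphi=0$ if $\Omega\ne0$.

In a general domain the horizontal sections degenerate and change topology, and our quantitative form of this argument is only of H\"older type. It loses a large power of the frequency, more than a Carleman inequality gains. We compensate for this by showing that $\varphi_3$ is smaller than {\it every} negative power of the frequency, up to the boundary. If $\tau$ is the Carleman parameter, the relevant frequencies are only slightly larger than $\tau^{1/2}$. For a suitable $\gamma\in(\frac12,1)$, the Carleman weight gives an exponential gain at distance $\tau^{-\gamma}$ from the wall, and the remaining layer is thin enough to be crossed by Taylor's formula.

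The following notation allows us to treat the two systems together.

\begin{Def}
Let $H$ be the closure of $\{u\in C_c^\infty(D)^3:\dv u=0\}$ in $L^2$. We put $y=u$, $X=H$ for \eqref{eq:S}, and $y=(u,\vartheta)$, $X=H\times L^2(D)$ for \eqref{eq:B}. We write $X^1=X\cap H^1_0$ and
$$
Z_T=C([0,T];X^1)\cap L^2(0,T;H^2).
$$
\end{Def}

Here is the main theorem.

\begin{Theorem}\label{Th:linear}
Let $\Omega_*>0$ and $\eps\in(0,1]$. For each of the systems \eqref{eq:S} and \eqref{eq:B} there is a constant $C$ with the following property. If $0<|\Omega|\le\Omega_*$, $T>0$ and $y_0\in X$, then there is $h\in L^2((0,T)\times\omega)$ such that $y(T)=0$ and
\begin{equation}\label{eq:cost}
\|h\|_{L^2}\le\exp\Big(C\big(1+T^{-1-\eps}+|\Omega|^{-\eps}\big)\Big)\|y_0\|_{L^2}.
\end{equation}
\end{Theorem}

\begin{Remark}\label{Rem:ball}
Nothing is assumed on the shape or topology of $D$, on the position of $\omega$, or on the angle between $e$ and $\Omega$. The condition $\Omega\neq0$ cannot be dropped. Indeed, as in the example of \cite{LZ}, let $D$ be the unit ball, $e=e_3$, and let $x_1g(|x|)$ be a Dirichlet eigenfunction of $-\Delta$ with eigenvalue $k^2$. For $\phi=g(|x|)(-x_2,x_1,0)$, both systems give
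$$
\frac{d}{dt}(u,\phi)+\nu k^2(u,\phi)=-(\Omega\times u,\phi).
$$
If $\Omega=0$, the datum $\phi$ cannot be brought to zero. For fixed $T$ and $\Omega\to0$, the energy inequality shows that doing so costs at least $c/|\Omega|$. We do not claim that the rates in \eqref{eq:cost} are optimal.
\end{Remark}

\begin{Remark}
The dual estimate \eqref{eq:obs} shows that one component of an unforced rotating Stokes flow, measured in $(0,T)\times\omega$, determines the whole flow at time $T$ in a Lipschitz stable way. When $\beta\ne0$, the temperature in \eqref{eq:B} does the same, since \eqref{eq:B} with $h=0$ becomes the adjoint system after the changes $\Omega\to-\Omega$ and $\vartheta=-\beta\theta$.
\end{Remark}

For the nonlinear equations we deduce the following.

\begin{Theorem}\label{Th:nonlinear}
Let $\Omega\ne0$ and $T>0$. Add $u\cdot\na u$ to the left side of the momentum equation in \eqref{eq:S} or \eqref{eq:B}, and $u\cdot\na\vartheta$ to that of the heat equation in \eqref{eq:B}. There are $c,C>0$ such that every $y_0\in X^1$ with $\|y_0\|_{H^1}\le c$ admits a control $h$ and a solution $y\in Z_T$ with
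$$
y(T)=0,\qquad \|h\|_{L^2}+\|y\|_{Z_T}\le C\|y_0\|_{H^1}.
$$
\end{Theorem}

\begin{Remark}
The linear bound on $h$ is impossible without rotation. In Remark \ref{Rem:ball} with $\Omega=0$, the right side becomes $(u\otimes u,\na\phi)$. By the energy inequality, a small datum $s\phi$ then requires $\|h\|_{L^2}\ge c|s|^{1/2}$.
\end{Remark}

The rest of the paper is arranged in four sections. Section 2 introduces the adjoint system and the weight functions. In Section 3 we show that smallness of the observed quantity spreads from $\omega$ up to the boundary. Section 4 contains the estimate which recovers the horizontal velocity. Theorem \ref{Th:linear} and Theorem \ref{Th:nonlinear} are proved in Section 5.

\section{The adjoint system and the weight functions}

After a rotation of the coordinates we may take $e=e_3$. We write
$$
\na_h=(\p_1,\p_2),\qquad \Delta_h=\p_1^2+\p_2^2,\qquad \na^\perp\chi=(-\p_2\chi,\p_1\chi,0),
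$$
and $d(x)={\rm dist}(x,\p D)$, $D_\delta=\{x\in D:d(x)>\delta\}$. The outer normal is $n$. Until the proof of Theorem \ref{Th:nonlinear}, constants may depend on $D,\omega,\nu,\kappa,\beta,\Omega_*,\eps$, but not on $T$, on the solution, or on $\Omega$ with $|\Omega|\le\Omega_*$.

Set $L_\nu=\p_t-\nu\Delta$ and $L_\kappa=\p_t-\kappa\Delta$. With time reversed, the adjoint of \eqref{eq:B} is
\begin{equation}\label{eq:adj}
\left\{
\begin{array}{l}
L_\nu\varphi-\Omega\times\varphi+\beta\theta e_3+\na\pi=0,\\
L_\kappa\theta=\varphi_3,\\
\dv\varphi=0,\qquad(\varphi,\theta)|_{\p D}=0.
\end{array}
\right.
\end{equation}
Its state is $Y=(\varphi,\theta)$, and the observed quantity is $w=\theta$. For \eqref{eq:S} we delete the second equation and put $\theta=0$, $\beta=0$, $\kappa=\nu$; the state is then $Y=\varphi$, and the observed quantity is $w=\varphi_3$.

We begin with the usual smoothing property.

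\begin{Lemma}\label{Lem:smooth}
If $Y(0)\in X$, then $Y$ is smooth in $(0,\infty)\times\overline D$. For integers $j,k\ge0$ and $0<s\le\min(t,1)$,
$$
\|\p_t^jY(t)\|_{H^k}\le C_{j,k}\,s^{-j-k/2}\|Y(t-s)\|_{L^2}.
$$
\end{Lemma}

\noindent{\bf Proof.} The system reads $Y_t+\cA Y=0$ with $\cA=A+B$. Here $A$ is the positive self-adjoint operator formed by the Stokes operator and the Dirichlet Laplacian. The operator $B$ is bounded on $X\cap H^k$ for every $k$, uniformly in $\Omega$, since the Helmholtz projection is bounded on $H^k$. Hence the semigroup is analytic, and $\|\cA^ie^{-s\cA}\|\le C_is^{-i}$ for $s\le1$. Elliptic regularity for the Stokes and Dirichlet problems \cite{Temam} gives
$$
\|Y\|_{H^{k+2}}\le C_k\|AY\|_{H^k}\le C_k\big(\|\cA Y\|_{H^k}+\|Y\|_{H^k}\big).
$$
By induction, $\|Y\|_{H^{2l}}\le C_l\sum_{i\le l}\|\cA^iY\|_{L^2}$. This proves the lemma for even $k$, and interpolation gives the odd orders. \fin

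The next lemma requires no boundary condition.

\begin{Lemma}\label{Lem:Taylor}
There is $\delta_0>0$ such that for $0<\delta\le\delta_0$, $k\ge1$ and $v\in H^k(D)$,
$$
\|v\|_{L^2(D)}\le C_k\big(\|v\|_{L^2(D_\delta)}+\delta^k\|v\|_{H^k(D)}\big).
$$
\end{Lemma}

\noindent{\bf Proof.} In one variable, Taylor's formula and the equivalence of norms on polynomials of degree less than $k$ give
$$
\|v\|_{L^2(0,2)}\le C_k\big(\|v\|_{L^2(1,2)}+\|v^{(k)}\|_{L^2(0,2)}\big).
$$
Apply this, after scaling, on each inner normal segment of length $2\delta$. Then square and integrate over $\p D$. \fin

We now define the weights. Fix
\begin{equation}\label{eq:exponents}
m=1+\eps,\qquad \sigma=1+\frac1m<2,\qquad \frac\sigma2<\gamma<1.
\end{equation}
For $0<t<T\le1$ let
$$
\tau(t)=\Big(\frac1t+\frac1{T-t}\Big)^m\ge\Big(\frac4T\Big)^m.
$$
Then $|\tau^{(j)}|\le C_j\tau^{1+j/m}$. Since $\tau^{-\sigma}\le\min(t,T-t)/\tau$, we also have
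\begin{equation}\label{eq:window}
|t'-t|\le\tau(t)^{-\sigma}\quad\Longrightarrow\quad t'\in(0,T)\ \text{ and }\ |\tau(t')-\tau(t)|\le C.
\end{equation}

Let $\omega_0$ be an open ball with $\overline{\omega_0}\subset\omega$. By a lemma of Fursikov and Imanuvilov \cite{FI} (see also \cite{Coron}), there is $\eta\in C^\infty(\overline D)$ such that
$$
\eta>0\ \text{ in }D,\qquad \eta=0\ \text{ on }\p D,\qquad \na\eta\ne0\ \text{ on }\overline D\setminus\omega_0.
$$
In particular $\eta$ is comparable to $d$. For $\lambda\ge1$ put
$$
\psi=e^{\lambda\eta},\qquad a=3\|\psi\|_{L^\infty}-\psi,\qquad a_*=\min a,\qquad a^*=\max a.
$$
Thus
\begin{equation}\label{eq:a}
a=a^*-(\psi-1),\qquad 2a_*>a^*.
\end{equation}
We use the norm $\|v\|_\tau=\|e^{-\tau a}v\|_{L^2((0,T)\times D)}$.

The following is the Carleman inequality of \cite{FI} for functions vanishing near the wall. We give the proof because we need it with the above $\tau$, and for the Laplacian as well as for the heat operator.

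\begin{Lemma}\label{Lem:Carleman}
There are $\lambda\ge1$ and $T_0>0$ with the following property. Let $T\le T_0$, and let $v\in C^\infty((0,T)\times\overline D)$ vanish in a neighborhood of $(0,T)\times\p D$. Assume that $v$ and each of its derivatives grow at most like a power of $\tau$. Then, for $P\in\{\Delta,L_\nu,L_\kappa\}$,
$$
\|v\|_\tau+\|\na v\|_\tau\le CT^{1/2}\|Pv\|_\tau+C\|\tau^{3/2}\one_{\omega_0}v\|_\tau.
$$
\end{Lemma}

\noindent{\bf Proof.} Up to a constant factor, $P=c\p_t-\Delta$ with $c\in\{0,1/\nu,1/\kappa\}$. Let $\Phi=-\tau a$, $z=e^\Phi v$ and $V=|\na\Phi|^2+c\Phi_t$. Then $e^\Phi Pv=S_1z+S_2z$, where
$$
S_1=-\Delta-V,\qquad S_2=c\p_t+2\na\Phi\cdot\na+\Delta\Phi.
$$
Integration by parts in $(0,T)\times D$ produces no boundary terms, and gives
\begin{align*}
2(S_1z,S_2z)={}&\iint4\na^2\Phi(\na z,\na z)+4\na^2\Phi(\na\Phi,\na\Phi)z^2\\
&+\iint\big(4c\na\Phi\cdot\na\Phi_t+c^2\Phi_{tt}-\Delta^2\Phi\big)z^2.
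\end{align*}
We have $\na\Phi=\lambda\tau\psi\na\eta$ and $\na^2\Phi=\tau\psi(\lambda^2\na\eta\otimes\na\eta+\lambda\na^2\eta)$. The last bracket is bounded by $C_\lambda\tau^{2+1/m}$, which is $o(\tau^3)$ as $T\to0$ because $m>1$. Below, $C_0,C_1,C_2$ depend only on $\eta$, and $T$ is small depending on $\lambda$. We get
$$
2(S_1z,S_2z)\ge\iint\big(4\lambda^4|\na\eta|^4-C_0\lambda^3\big)\tau^3\psi^3z^2-C_0\iint\lambda\tau\psi|\na z|^2.
$$
Moreover,
\begin{align*}
\iint\lambda\tau\psi|\na z|^2&=(S_1z,\lambda\tau\psi z)+\iint\lambda\tau\Big(\psi V+\frac12\Delta\psi\Big)z^2\\
&\le\frac{\|S_1z\|_{L^2}^2}{C_0+1}+C_1\iint\lambda^3\tau^3\psi^3z^2.
\end{align*}
Since $\|Pv\|_\tau^2\ge\|S_1z\|_{L^2}^2+2(S_1z,S_2z)$, it follows that
$$
\|Pv\|_\tau^2\ge\iint\lambda\tau\psi|\na z|^2+\iint\big(4\lambda^4|\na\eta|^4-C_2\lambda^3\big)\tau^3\psi^3z^2.
$$
Fix $\lambda$ so that the last bracket is at least $1$ outside $\omega_0$. As $e^\Phi\na v=\na z-z\na\Phi$, we obtain
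$$
\|\tau^{3/2}v\|_\tau+\|\tau^{1/2}\na v\|_\tau\le C\|Pv\|_\tau+C\|\tau^{3/2}\one_{\omega_0}v\|_\tau.
$$
The lemma follows from $\tau\ge1/T\ge1$. \fin

From now on $\lambda$ is fixed.

\section{Smallness of the observed quantity}

We first eliminate all the unknowns except $w$. For $\beta=0$ this is the classical derivation of the viscous Poincar\'e equation, see \cite{Green}.

\begin{Proposition}\label{Prop:scalar}
In $(0,\infty)\times D$ we have $Qw=0$, where
$$
Q=\Delta L_\nu^2L_\kappa+(\Omega\cdot\na)^2L_\kappa+\beta\Delta_hL_\nu.
$$
\end{Proposition}

\noindent{\bf Proof.} Note that $\curl(\Omega\times\varphi)=-\Omega\cdot\na\varphi$. Apply $\curl$ and $\curl\curl$ to the first equation of \eqref{eq:adj}. The third components are
\begin{align*}
&L_\nu(\curl\varphi)_3+\Omega\cdot\na\varphi_3=0,\\
&-L_\nu\Delta\varphi_3+\Omega\cdot\na(\curl\varphi)_3-\beta\Delta_h\theta=0.
\end{align*}
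Therefore
$$
\big(\Delta L_\nu^2+(\Omega\cdot\na)^2\big)\varphi_3+\beta\Delta_hL_\nu\theta=0.
$$
If $w=\theta$, substitute $\varphi_3=L_\kappa\theta$. If $w=\varphi_3$, then $\beta=0$ and we apply $L_\kappa$. \fin

Let $Y(0)\ne0$. We compare the two quantities
\begin{equation}\label{eq:MO}
\cO=\|w\|_{L^2((0,T)\times\omega)},\qquad M=\max_{0<t<T}r(t)\|Y(t)\|_{L^2},
\end{equation}
where
$$
r=\exp\Big(-a^*\tau+\frac92\lambda\tau^{1-\gamma}\Big).
$$
The maximum is positive, and it is attained because $r$ tends to zero at both ends of $(0,T)$.

As in \cite{Gue,CG}, we apply Carleman inequalities to an equation for the observed quantity which lacks the required boundary conditions, and we bound the resulting errors by the regularity of the full system. The additional point is a cutoff at distance $\tau^{-\gamma}$ from the wall, which yields a gain of arbitrary order.

\begin{Proposition}\label{Prop:small}
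There is $T_1>0$ with the following property. Let $T\le T_1$ and suppose that $\cO\le M$. Let $t_*$ be a point where the maximum in \eqref{eq:MO} is attained, set $\mu=\tau(t_*)$, and normalize $Y$ by $\|Y(t_*)\|_{L^2}=1$. Then
\begin{equation}\label{eq:C2}
\|Y(t_*)\|_{C^2(\overline D)}\le C\mu^4,
\end{equation}
and for every $N$,
\begin{equation}\label{eq:negligible}
\sum_{|\alpha|\le3}\|\p_{t,x}^\alpha w(t_*)\|_{L^\infty(D)}\le C_N\mu^{-N}.
\end{equation}
\end{Proposition}

\noindent{\bf Proof.} By \eqref{eq:window}, $r(t')$ is comparable to $r(t)$ when $|t'-t|\le\tau(t)^{-\sigma}$. Lemma \ref{Lem:smooth} with $s=\tau(t)^{-\sigma}$ thus gives
\begin{equation}\label{eq:reg}
r(t)\|\p_t^jY(t)\|_{H^k}\le C_{j,k}\,\tau(t)^{\sigma(j+k/2)}M,\qquad 0<t<T.
\end{equation}
Since $M=r(t_*)$, $\sigma<2$ and $H^4\subset C^2(\overline D)$, this contains \eqref{eq:C2}.

\medskip
{\bf Step 1.} The Carleman estimate for $Q$.

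Take $\xi_0\in C^\infty(\R)$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$
\xi=\xi_0(\tau^\gamma\eta),\qquad W=\xi w,\qquad
\ell=\sum_{|\alpha|\le6}\|\tau^{3/2}\one_{\omega_0}\p^\alpha_{t,x}w\|_\tau.
$$
For small $T$ we have $W=w$ on $(0,T)\times\omega_0$. By Lemma \ref{Lem:smooth}, $W$ and all its derivatives satisfy the assumptions of Lemma \ref{Lem:Carleman}. Let $Q_0=\Delta L_\nu^2L_\kappa$. Three applications of that lemma give
\begin{align*}
\|\na^2L_\kappa W\|_\tau&\le CT^{1/2}\|\na\Delta L_\kappa W\|_\tau+C\ell\\
&\le CT\|L_\nu\Delta L_\kappa W\|_\tau+C\ell\le CT^{3/2}\|Q_0W\|_\tau+C\ell.
\end{align*}
Using the factors of $Q_0$ in another order, we get the same bound for $\|\na^2L_\nu W\|_\tau$. Using all four factors, we get it for $\|W\|_\tau$. Hence the last two terms of $Q$ can be absorbed for small $T$, and
\begin{equation}\label{eq:CarQ}
\|W\|_\tau\le C\|QW\|_\tau+C\ell.
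\end{equation}

\medskip
{\bf Step 2.} Exponential smallness away from the wall.

By Proposition \ref{Prop:scalar}, $QW=[Q,\xi]w$. This function is supported in $\{\eta\le2\tau^{-\gamma}\}$ and is bounded by $C\tau^C\sum_{|\alpha|\le7}|\p_{t,x}^\alpha w|$. On that set $\lambda\eta\le1$ for small $T$, so that $\psi-1\le2\lambda\eta\le4\lambda\tau^{-\gamma}$. By \eqref{eq:a},
$$
e^{-\tau a}\le r\,e^{-\lambda\tau^{1-\gamma}/2}\qquad\text{on }\{\eta\le2\tau^{-\gamma}\}.
$$
As $\gamma<1$, the exponential dominates any power of $\tau$, and \eqref{eq:reg} yields $\|QW\|_\tau\le CM$.

To bound $\ell$, choose $\zeta\in C_c^\infty(\omega)$ with $\zeta\ge0$ and $\zeta=1$ on $\omega_0$. We integrate by parts in $t$ and $x$, and use \eqref{eq:reg}, $1/r\le e^{a^*\tau}$ and \eqref{eq:a}:
\begin{align*}
\ell^2&\le C\sum_{|\alpha|\le6}(-1)^{|\alpha|}\iint w\,\p^\alpha_{t,x}\big(\zeta\tau^3e^{-2a_*\tau}\p^\alpha_{t,x}w\big)\\
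&\le C\cO M\sup_{\tau\ge1}\tau^Ce^{-(2a_*-a^*)\tau}\le C\cO M\le CM^2.
\end{align*}
So \eqref{eq:CarQ} gives $\|W\|_\tau\le CM$. On $\{\eta\ge5\tau^{-\gamma}\}$ we have $W=w$ and $\psi-1\ge5\lambda\tau^{-\gamma}$. Consequently
\begin{equation}\label{eq:interior}
\iint_{\{\eta\ge5\tau^{-\gamma}\}}r^2e^{\lambda\tau^{1-\gamma}}|w|^2\,dx\,dt\le CM^2.
\end{equation}

\medskip
{\bf Step 3.} Crossing the boundary layer.

Let $I=[t_*,t_*+\mu^{-\sigma}]$. On $I$ we have $|\tau-\mu|\le C$, and $r$ is comparable to $M$. Thus \eqref{eq:reg} becomes
\begin{equation}\label{eq:regI}
\|\p_t^jw(t)\|_{H^k}\le C_{j,k}\,\mu^{\sigma(j+k/2)},\qquad t\in I.
\end{equation}
Take $\delta=C_3\mu^{-\gamma}$, with $C_3$ so large that $\eta\ge5\tau^{-\gamma}$ on $I\times D_\delta$. For small $T$ we have $\delta\le\delta_0$. By \eqref{eq:interior}, \eqref{eq:regI} and Lemma \ref{Lem:Taylor},
$$
\|w\|_{L^2(I\times D)}\le C_k\Big(e^{-\lambda\mu^{1-\gamma}/2}+\mu^{-(\gamma-\sigma/2)k}\Big)
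$$
for every $k$. In view of \eqref{eq:exponents}, the left side is $O(\mu^{-N})$ for every $N$.

Finally let $\widetilde w(s,x)=w(t_*+\mu^{-\sigma}s,x)$ on the fixed Lipschitz domain $(0,1)\times D\subset\R^4$. Its $L^2$ norm is again $O(\mu^{-N})$ for every $N$, and $\|\widetilde w\|_{H^{12}}\le C\mu^{12}$ by \eqref{eq:regI}. Since
$$
\|\widetilde w\|_{C^3}\le C\|\widetilde w\|_{H^6}\le C\|\widetilde w\|_{L^2}^{1/2}\|\widetilde w\|_{H^{12}}^{1/2},
$$
and going back to the variable $t$ costs at most $\mu^{3\sigma}$, we obtain \eqref{eq:negligible}. \fin

\section{Recovery of the horizontal velocity}

Let $\mathcal T$ be the set of $\chi\in C_c^\infty(\R^3)$ such that $\na_h\chi$ is supported in $D$. We do not require $\chi$ itself to vanish outside $D$. It may take nonzero constant values on the holes of a horizontal section, and this freedom is needed when the sections are not simply connected.

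The key estimate is the following statement about a single vector field.

\begin{Proposition}\label{Prop:static}
Let $f\in C^1(\overline D)^3$ satisfy $\dv f=0$, $f\cdot n=0$ on $\p D$, and $\|f\|_{C^1}\le1$. Suppose that for some $\rho>0$,
\begin{equation}\label{eq:hyp}
\|f_3\|_{L^\infty}\le\rho,\qquad\Big|\int_Df\cdot\na^\perp\chi\,dx\Big|\le\rho\|\chi\|_{H^4(\R^3)}\quad\text{for all }\chi\in\mathcal T.
\end{equation}
Then $\|f\|_{L^2}\le C\rho^{1/18}$, where $C$ depends only on $D$.
\end{Proposition}

\begin{Remark}
One would like to test \eqref{eq:hyp} with a cutoff of $f$. Correcting the divergence section by section would involve constants which degenerate with the sections. Instead we discard the horizontal streamlines which come close to the wall. This preserves the divergence condition exactly.
\end{Remark}

\noindent{\bf Proof.} We may assume that $\rho$ is small. Put $\delta=\rho^{2/9}$, so that $\rho\le\delta^2$, and $U=D_\delta$. Then $\p U$ is a smooth surface of bounded area with unit normal $\na d$. Let $j_\delta$ be an even standard mollifier supported in the ball of radius $\delta/2$.

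\medskip
{\bf Step 1.} An approximate stream function.

Let $F=j_\delta*(f\one_D)$. Since $f\cdot n=0$, we have $\dv F=0$ in $\R^3$. Also $|\na^kF_3|\le C_k\rho\delta^{-k}$ in $\R^3$, while $|F-f|\le C\delta$ and $|\na F|\le C$ on $\overline U$. Define
$$
q(x)=\int_{-\infty}^{x_1}F_2(s,x_2,x_3)\,ds,\qquad R(x)=\int_{-\infty}^{x_1}\p_3F_3(s,x_2,x_3)\,ds.
$$
Then $\na^\perp q=(F_1+R,F_2,0)$, with $|R|\le C\rho/\delta$ and $|\na R|\le C\rho/\delta^2$. Hence on $\overline U$,
\begin{equation}\label{eq:q}
|\na^\perp q-F|+|\na^\perp q-f|\le C\delta,\qquad|\na_hq|+|\Delta_hq|\le C.
\end{equation}

\medskip
{\bf Step 2.} The streamlines which meet $\p U$.

Let $\Psi(x)=(q(x),x_3)$, and set
$$
E=\Psi(\p U)\subset\R^2,\qquad G=\{x\in U:\Psi(x)\notin E\}.
$$
The set $E$ is compact. The Jacobian of $\Psi$ restricted to $\p U$ is
$$
|(\na q\times e_3)\cdot\na d|=|\na^\perp q\cdot\na d|.
$$
The function $f\cdot\na d$ is Lipschitz near $\p D$ and vanishes on $\p D$. So by \eqref{eq:q} this Jacobian is at most $C\delta$, and the area formula gives
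\begin{equation}\label{eq:E}
|E|\le C\delta.
\end{equation}
We claim that
\begin{equation}\label{eq:bad}
\int_{U\setminus G}|\na_hq|^2\,dx\le C\delta^{1/2}.
\end{equation}

Choose $\xi\in C_c^\infty(U)$ with $0\le\xi\le1$, $\xi=1$ on $D_{2\delta}$ and $|\na\xi|\le C/\delta$. For $z\in\R$ let $E_z=\{s:(s,z)\in E\}$, and
$$
b_1(z)=\int_{\{x_3=z\}}\xi\,\one_{E_z}(q)|\na_hq|^2,\qquad
b_2(z)=\int_{\{x_3=z\}}\big|\na_h\cdot(\xi\na_hq)\big|.
$$
By \eqref{eq:q} and $|D\setminus D_{2\delta}|\le C\delta$, we have $b_1\le C$ and $\int b_2\,dz\le C$. The function $H_z(s)=|E_z\cap(-\infty,s)|$ is Lipschitz, with $0\le H_z\le|E_z|$. By the chain rule, $\na_h\big(H_z(q)\big)=\one_{E_z}(q)\na_hq$ almost everywhere in the plane $\{x_3=z\}$. Integrating by parts in that plane, we find
$$
b_1(z)=-\int_{\{x_3=z\}}H_z(q)\,\na_h\cdot(\xi\na_hq)\le|E_z|\,b_2(z).
$$
As $b_1\le Cb_1^{1/2}$, the Cauchy-Schwarz inequality and \eqref{eq:E} give
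$$
\int b_1\,dz\le C\int|E_z|^{1/2}b_2(z)^{1/2}\,dz\le C|E|^{1/2}\le C\delta^{1/2}.
$$
The part of $U$ where $\xi\ne1$ contributes at most $C\delta$ to \eqref{eq:bad}, so the claim is proved.

\medskip
{\bf Step 3.} The remaining streamlines.

Let $v=\one_G\na^\perp q$. We check that $\dv v=0$ in $\R^3$. Take smooth functions $\Gamma_i:\R^2\to[0,1]$ which vanish near $E$ and converge pointwise to $\one_{\R^2\setminus E}$. The field $\Gamma_i(\Psi)\na^\perp q$ is divergence free, because $\na^\perp q$ is divergence free and orthogonal to both $\na q$ and $e_3$. It vanishes near $\p U$, so it remains divergence free after multiplication by $\one_U$. Now let $i\to\infty$.

Thus $g=j_\delta*v$ belongs to $C_c^\infty(D)^3$, with $g_3=0$, $\dv g=0$ and $\|g\|_{C^4}\le C\delta^{-4}$. The function
$$
\chi(x)=\int_{-\infty}^{x_1}g_2(s,x_2,x_3)\,ds
$$
satisfies $\na^\perp\chi=g$. In each horizontal plane it is constant, hence zero, outside a fixed large disc, and it vanishes for large $|x_3|$. So $\chi\in\mathcal T$ and $\|\chi\|_{H^4}\le C\delta^{-4}$. By \eqref{eq:q} and \eqref{eq:hyp},
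$$
\int_G|\na_hq|^2\,dx\le\int F\cdot v\,dx+C\delta=\int_Df\cdot g\,dx+C\delta\le C\rho\delta^{-4}+C\delta.
$$
Together with \eqref{eq:q}, \eqref{eq:bad} and $|D\setminus U|\le C\delta$, this gives
$$
\|f\|_{L^2}^2\le C\big(\delta^{1/2}+\rho\delta^{-4}\big)\le C\rho^{1/9},
$$
which is the desired bound. \fin

We now apply this to the adjoint system. It is the only place where $\Omega\ne0$ is used.

\begin{Proposition}\label{Prop:recover}
Let $0<|\Omega|\le\Omega_*$, and let $Y$ solve the adjoint system. Suppose that at some time $t>0$, with $K,\Theta>0$,
$$
\|\varphi\|_{C^2}\le K,\qquad\|\varphi_3\|_{C^1}+\|\p_t\varphi_3\|_{L^\infty}+\|\theta\|_{L^\infty}\le\Theta.
$$
Then at that time
$$
\|\varphi\|_{L^2}\le CK^{17/18}\big(\Theta/|\Omega|\big)^{1/18}.
$$
\end{Proposition}

\noindent{\bf Proof.} Let $\chi\in\mathcal T$ and $g=\na^\perp\chi$. The field
$$
\curl g=(-\p_1\p_3\chi,-\p_2\p_3\chi,\Delta_h\chi)=e_3\Delta\chi-\na\p_3\chi
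$$
is divergence free and compactly supported in $D$. Both $\varphi$ and $\varphi_t$ are orthogonal to gradients in $L^2(D)$. Hence
$$
(\varphi_t,\curl g)=\int_D\p_t\varphi_3\,\Delta\chi,\qquad
(\Delta\varphi,\curl g)=(\varphi,\Delta\curl g)=\int_D\varphi_3\,\Delta^2\chi.
$$
Moreover $-(\Omega\times\varphi,\curl g)=(\Omega\cdot\na\varphi,g)$. Testing the first equation of \eqref{eq:adj} with $\curl g$, we obtain
\begin{equation}\label{eq:identity}
\int_D(\Omega\cdot\na\varphi)\cdot\na^\perp\chi\,dx
=-\int_D\big(\p_t\varphi_3\,\Delta\chi-\nu\varphi_3\,\Delta^2\chi+\beta\theta\,\Delta_h\chi\big)\,dx.
\end{equation}

Put $f=(C_4K|\Omega|)^{-1}\,\Omega\cdot\na\varphi$, where the numerical constant $C_4$ ensures that $\|f\|_{C^1}\le1$. Clearly $\dv f=0$. Since $\varphi=0$ on $\p D$, we have there
$$
\Omega\cdot\na\varphi=(\Omega\cdot n)\p_n\varphi,\qquad n\cdot\p_n\varphi=\dv\varphi=0,
$$
so that $f\cdot n=0$. By \eqref{eq:identity} and $|\Omega|\le\Omega_*$, the conditions \eqref{eq:hyp} hold with $\rho=C\Theta/(K|\Omega|)$. Poincar\'e's inequality in the direction of $\Omega$ gives $\|\varphi\|_{L^2}\le CK\|f\|_{L^2}$, and Proposition \ref{Prop:static} finishes the proof. \fin

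\section{Proof of Theorem \ref{Th:linear} and Theorem \ref{Th:nonlinear}}

We use the classical duality between null controllability and observability, in the following form.

\begin{Lemma}[{\cite[Section 2.3]{Coron}}]\label{Lem:dual}
Let $S(t)$ be a strongly continuous semigroup on a Hilbert space $X$, and let $\mathcal B$ be a bounded operator from a Hilbert space $\mathcal U$ to $X$. Suppose that
$$
\|S(T)^*Y_0\|_X\le\mathcal K\,\|\mathcal B^*S(\cdot)^*Y_0\|_{L^2(0,T;\,\mathcal U)}\qquad\text{for all }Y_0\in X.
$$
Then for every $y_0\in X$ there is $h$ such that $\|h\|_{L^2(0,T;\,\mathcal U)}\le\mathcal K\|y_0\|_X$ and
$$
S(T)y_0+\int_0^TS(T-t)\mathcal Bh(t)\,dt=0.
$$
\end{Lemma}

\noindent{\bf Proof of Theorem \ref{Th:linear}.} In our setting $\mathcal U=L^2(\omega)$, the function $Y(t)=S(t)^*Y_0$ solves the adjoint system, and $\mathcal B^*Y=w|_\omega$. Assume first that
\begin{equation}\label{eq:Tsmall}
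T\le\min\big(T_2,|\Omega|^{\eps/m}\big),
\end{equation}
where $T_2\le T_1$ will be chosen independently of $\Omega$. We claim that $M\le\cO$ for every $Y_0\ne0$.

If not, Proposition \ref{Prop:small} applies, and we adopt its notation and normalization. By \eqref{eq:Tsmall}, $\mu\ge T^{-m}\ge|\Omega|^{-\eps}$, that is, $|\Omega|^{-1}\le\mu^{1/\eps}$. We have either $(\varphi_3,\theta)=(w,0)$ or $(\varphi_3,\theta)=(L_\kappa w,w)$. In both cases, \eqref{eq:C2} and \eqref{eq:negligible} allow us to use Proposition \ref{Prop:recover} at time $t_*$ with $K=C\mu^4$ and $\Theta=C_N\mu^{-N}$. Fixing $N\ge90+1/\eps$, we get
$$
1=\|Y(t_*)\|_{L^2}\le C\mu^4\big(\mu^{1/\eps-N}\big)^{1/18}+C\mu^{-N}\le C\mu^{-1}\le CT_2.
$$
This is absurd if $T_2$ is small, and the claim follows.

By Lemma \ref{Lem:smooth} and $r(T/2)\ge\exp(-a^*(4/T)^m)$, we conclude that
\begin{equation}\label{eq:obs}
\|Y(T)\|_{L^2}\le C\|Y(T/2)\|_{L^2}\le\frac{CM}{r(T/2)}\le e^{C/T^m}\|w\|_{L^2((0,T)\times\omega)}.
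\end{equation}
Under the condition \eqref{eq:Tsmall}, Lemma \ref{Lem:dual} therefore gives a null control with cost $e^{C/T^m}$.

For general $T$, apply this on $(0,T')$ with $T'=\min(T,T_2,|\Omega|^{\eps/m})$, and take $h=0$ afterwards. Since
$$
(T')^{-m}\le T_2^{-m}+T^{-1-\eps}+|\Omega|^{-\eps},
$$
we obtain \eqref{eq:cost}. \fin

It remains to treat the nonlinear equations. We iterate the linear result on a geometric sequence of time intervals. This is a standard way to use a bound on the cost, in the spirit of \cite{LR,LTT}.

\medskip
\noindent{\bf Proof of Theorem \ref{Th:nonlinear}.} Constants may now depend on $\Omega$, and we may assume $T\le1$.

\medskip
{\bf Step 1.} One time interval.

Let $0<s\le1$. The linear system with an additional source $g$ obeys the usual estimate
$$
\|y\|_{Z_s}\le C\big(\|y_0\|_{H^1}+\|h\|_{L^2}+\|g\|_{L^2((0,s)\times D)}\big).
$$
For $y,y'\in Z_s$, with $u$ the velocity part of $y$, we have
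$$
\|u\cdot\na y'\|_{L^2((0,s)\times D)}\le\|u\|_{L^2L^\infty}\|\na y'\|_{L^\infty L^2}\le C\|y\|_{Z_s}\|y'\|_{Z_s}.
$$
Both constants are independent of $s$. Theorem \ref{Th:linear} with $\eps=1$ provides a control $h$ and a solution $\overline y$ of the linear system such that
$$
\overline y(0)=y_0,\qquad\overline y(s)=0,\qquad\|h\|_{L^2}+\|\overline y\|_{Z_s}\le e^{C/s^2}\|y_0\|_{H^1}.
$$
If $\|\overline y\|_{Z_s}$ is below a fixed constant, the contraction principle gives a solution $y$ of the nonlinear system, with the same datum and control, such that $\|y-\overline y\|_{Z_s}\le C\|\overline y\|_{Z_s}^2$. Hence there is $\Lambda>0$, independent of $s$, such that $e^{\Lambda/s^2}\|y_0\|_{H^1}\le1$ implies
\begin{equation}\label{eq:onestep}
\|h\|_{L^2}+\|y\|_{Z_s}\le e^{\Lambda/s^2}\|y_0\|_{H^1},\qquad\|y(s)\|_{H^1}\le e^{\Lambda/s^2}\|y_0\|_{H^1}^2.
\end{equation}

\medskip
{\bf Step 2.} Iteration.

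Divide $[0,T)$ into consecutive intervals $[t_j,t_{j+1})$ of lengths $s_j=\frac T5(\frac45)^j$, $j\ge0$. Then $\Lambda/s_j^2=\Lambda'b^j$, where $\Lambda'=25\Lambda/T^2$ and $b=25/16$. Assume that $\|y_0\|_{H^1}\le e^{-3\Lambda'}$. We show by induction that Step 1 can be applied on every interval, and that
\begin{equation}\label{eq:induction}
\|y(t_j)\|_{H^1}\le e^{-3\Lambda'(b^j-1)}\|y_0\|_{H^1}.
\end{equation}
This is trivial for $j=0$. If it holds for $j$, then $\|y(t_j)\|_{H^1}\le e^{-3\Lambda'b^j}$. So Step 1 applies on the next interval, and \eqref{eq:onestep} gives
$$
\|y(t_{j+1})\|_{H^1}\le e^{-2\Lambda'b^j}\|y(t_j)\|_{H^1}.
$$
Since $3b<5$, we obtain \eqref{eq:induction} for $j+1$.

By \eqref{eq:onestep} and \eqref{eq:induction}, the norms of $h$ and $y$ on the $j$-th interval are at most $e^{3\Lambda'-2\Lambda'b^j}\|y_0\|_{H^1}$. These bounds are summable in $j$. Thus $y\in Z_T$, $y(T)=0$, and $\|h\|_{L^2}+\|y\|_{Z_T}\le C\|y_0\|_{H^1}$. \fin

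\end{document}
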